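\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\title[Tangentially degenerate space curves]
{On the existence of tangentially degenerate\\ complex space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm0}{Theorem}[section]
\newtheorem{prop0}[thm0]{Proposition}
\newtheorem{coro0}[thm0]{Corollary}

\theoremstyle{definition}
\newtheorem{defn0}[thm0]{Definition}
\newtheorem{rem0}[thm0]{Remark}

\begin{document}

\begin{abstract}
We prove that there are irreducible, non-planar algebraic curves in the complex projective space $\Pj^3$ whose general tangent line meets the curve again. This answers a question raised by Terracini in 1932, and shows that the tangential trisecant lemma fails in characteristic zero when arbitrary singularities are allowed. The curves have arbitrarily large degree, and each of them carries a one-parameter family of skew quadrilaterals which are both inscribed and circumscribed. They come from linear differential systems on the square torus with finite projective monodromy.
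\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\Pj^3$ be an irreducible complex algebraic curve, not contained in a plane. By the classical trisecant lemma, the line joining two general points of $C$ contains no third point of $C$. If the two points come together, one is led to the following question, which goes back to Terracini \cite{Terracini}:
\smallskip

({\bf Q}) can the tangent line at a general point of $C$ meet $C$ at another point?
\smallskip

\noindent When this happens, $C$ is called {\it tangentially degenerate}. Meeting a curve is one condition on a line of $\Pj^3$, so one expects that only finitely many tangent lines meet $C$ again. The statement that this is always the case is known as the {\it tangential trisecant lemma}.

Unlike the usual trisecant lemma, this statement cannot be proved by a computation at general points, because Terracini found transcendental curves for which it fails. It also fails for algebraic curves in positive characteristic (see \cite{Kaji86, EstevesHomma}). In characteristic zero it has been established under restrictions on the singularities. Kaji \cite{Kaji86} proved it when the map from the normalization of $C$ to the projective space is unramified, in particular for smooth curves. Bolognesi and Pirola \cite{BolPir} proved it for locally toric curves, whose branches are parametrized by monomials. Kaji \cite{Kaji14} then extended both results: for a space curve, it is enough that the three positive vanishing orders of the hyperplane sections along each branch have no common factor. As far as we know, question ({\bf Q}) has remained open for curves with arbitrary singularities.

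We show that the answer to ({\bf Q}) is {\it yes}. Let $Y$ be the smooth projective curve of genus $9$ with affine equation
\begin{equation}\label{eq:Y}
v^4=u^8+14u^4+1.
\end{equation}
In Theorem \ref{main} we obtain morphisms $\phi:Y\to\Pj^3$, with non-planar images $C$ of arbitrarily large degree, with the following property. The four points of $Y$ over a general value of $u$ are mapped to the vertices of a skew quadrilateral, and the tangent line to $C$ at each vertex passes through the next one.

The construction starts from the remark that a moving quadrilateral with vertices $x_0,\dots,x_3$ has this tangency property when it solves a {\it cyclic} differential system $x_j'=a_jx_j+b_jx_{j+1}$. Systems of this shape are familiar from the theory of Miura transformations \cite{DS}. In general the four vertices describe four different transcendental curves, and the problem is to make them describe a single algebraic curve. We use a four-dimensional family of cyclic systems which are compatible with the rotations and translations of a square lattice. Their projective monodromy is generated by an element of order $2$ and an element of order $4$. If the product of the two has order $3$, both difficulties disappear. The monodromy is finite, so the curves are algebraic, as in the classical work of Schwarz and Klein \cite{Klein}. Moreover the four curves coincide, because $3$ is prime to $4$.

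The main point is to find a member of the family for which the product has order $3$. A $4\times4$ matrix whose cube is scalar has a repeated eigenvalue, so we need a resonant singularity without logarithms. We first describe explicitly some reducible members of the family, in which one logarithm is absent for free. Then we deform them, using a rigidity argument which is a special case of an inequality of Scott \cite{Scott}. This last step proves existence, but it does not provide equations for $C$.

Section \ref{sec:prel} collects the standard facts that we need on elliptic functions, triangle groups and regular singular points. In Section \ref{sec:main} we introduce the cyclic systems, study their reducible members and prove the theorem.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
We work over $\C$, and $i=\sqrt{-1}$. Let $\Lambda=\Z[i]\varpi$, with $\varpi>0$, be the square lattice whose Weierstrass function satisfies
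$$(\wp')^2=4\wp^3-4\wp .$$
Then $\wp(iz)=-\wp(z)$, and $z^2\wp(z)=\sum_{n\geq0}p_nz^n$, where $p_0=1$ and $p_n=0$ unless $4$ divides $n$. We denote by $E^\circ$ the affine curve $(\C\setminus\Lambda)/\Lambda$. When the argument of a function is omitted, it is $z$.

\begin{defn0}
An irreducible curve $C\subset\Pj^3$, not contained in a plane, is \emph{tangentially degenerate} if for a general $P\in C$ the tangent line to $C$ at $P$ contains a point of $C$ different from $P$.
\end{defn0}

\subsection{Elliptic functions of the second kind}
Let $\Bc$ be the set of meromorphic functions $b$ on $\C$ such that:
\begin{itemize}
\item[$\bullet$] $b$ is holomorphic outside $\Lambda$, and $b(z)=z^{-2}+O(z^{-1})$ at the origin;
\item[$\bullet$] $b(z+\omega)=\chi(\omega)b(z)$ for all $\omega\in\Lambda$, where $\chi:\Lambda\to\C^*$ is a character depending on $b$.
\end{itemize}

\begin{prop0}\label{param}
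The formula
\begin{equation}\label{eq:logder}
\frac{b'}{b}=\nu+\frac12\sum_{a=1}^2\frac{\wp'+\wp'(Q_a)}{\wp-\wp(Q_a)}
\end{equation}
defines a surjection $(Q_1,Q_2,\nu)\mapsto b$ from $E^\circ\times E^\circ\times\C$ to $\Bc$, with finite fibers. The coefficients of $z^2b(z)=1+\nu z+\cdots$ are regular functions of $(Q_1,Q_2,\nu)$. Moreover
\begin{equation}\label{eq:norm}
b(z)b(-z)=(\wp-\wp(Q_1))(\wp-\wp(Q_2)).
\end{equation}
\end{prop0}
\begin{proof}
If $b\in\Bc$, then $b'/b$ is elliptic. By the residue theorem $b$ has two zeros $Q_1,Q_2$ modulo $\Lambda$, counted with multiplicity. The function $\frac12(\wp'+\wp'(Q))/(\wp-\wp(Q))$ has simple poles at $Q$ and $0$, with residues $1$ and $-1$, and no other poles. This gives \eqref{eq:logder}. Conversely, the right hand side of \eqref{eq:logder} is elliptic with simple poles and integral residues, and it is the logarithmic derivative of a unique $b\in\Bc$. Its expansion at the origin is $-2/z+\nu+O(z)$, with coefficients which are polynomials in $\nu$, $\wp(Q_a)$, $\wp'(Q_a)$. Finally, the two sides of \eqref{eq:norm} are elliptic functions with the same divisor and the same leading term.
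\end{proof}

\subsection{A triangle group}\label{sec:group}
Let $z:\Hc\to\C\setminus\Lambda$ be the universal covering. Let $\Gamma$ be the group of all the automorphisms $g$ of $\Hc$ which lift a map $z\mapsto i^rz+\omega$, $\omega\in\Lambda$. The exponent $r=r(g)$ gives a homomorphism $\Gamma\to\Z/4$.

The group $\Gamma$ is the triangle group of type $(2,4,\infty)$ attached to the triangle with vertices $\varpi/2$, $(1+i)\varpi/2$, $0$, the last vertex being removed. Thus
$$\Gamma=\langle g_2,g_4,g_\infty\mid g_2^2=g_4^4=g_\infty g_2g_4=1\rangle,$$
where $g_2,g_4,g_\infty$ lift the rotations $z\mapsto\varpi-z$, $z\mapsto iz+\varpi$, $z\mapsto iz$ respectively. Each of $g_2,g_4$ has a fixed point in $\Hc$. The element $g_\infty$ generates the stabilizer of a component $\Dc$ of the inverse image of a small punctured disc around $0$, and it acts on $\Dc$ by $\log z\mapsto\log z+\pi i/2$. The deck transformations of $\Hc\to\C\setminus\Lambda$ are generated by the conjugates of $g_\infty^4$ in $\Gamma$.

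\begin{rem0}\label{curveY}
Let $N\subset\Gamma$ be the subgroup generated by the conjugates of $g_\infty^3$. Then $\Gamma/N$ is the triangle group of type $(2,4,3)$, i.e. the octahedral group of order $24$. The group $N$ acts freely on $\Hc$, and $\Hc/N$ is the Riemann sphere minus the eight vertices of a cube. In a suitable coordinate these are the roots of $u^8+14u^4+1$ (see \cite{Klein}).

Put $\Gamma_0=N\cap\ker r$. Since $r$ takes the value $3$ on all the conjugates of $g_\infty^3$, the covering $\Hc/\Gamma_0\to\Hc/N$ is cyclic of degree $4$, with the same monodromy, of order $4$, around the eight punctures. Hence $\Hc/\Gamma_0$ is the complement of eight points in the curve $Y$ of \eqref{eq:Y}. We call $\sigma$ the automorphism of $Y$ induced by $g_\infty^{-3}$. It generates the Galois group of $u:Y\to\Pj^1$, and $r(g_\infty^{-3})=1$.
\end{rem0}

\subsection{Regular singular points}
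Consider a linear system with convergent coefficients
\begin{equation}\label{eq:fuchs}
zy'=(A_0+A_1z^4+A_2z^8+\cdots)\,y.
\end{equation}
In the variable $z^4$ it has a singularity of the first kind at the origin. Let $S$ be its monodromy in that variable, i.e. the operator on solutions induced by $\log z\mapsto\log z+\pi i/2$. The eigenvalues of $A_0$ are called the \emph{exponents} of the system. We use the following facts, for which we refer to Chapter 4 of \cite{CL}.

\begin{prop0}\label{frob}
The eigenvalues of $S$, with multiplicity, are the numbers $e^{\pi is/2}$, where $s$ runs over the exponents. The eigenvectors of $S$ are the series
$$y=z^s\sum_{n\geq0}y^{(n)}z^{4n},\qquad y^{(0)}\neq0,$$
whose coefficients satisfy
\begin{equation}\label{eq:rec}
(s+4n-A_0)\,y^{(n)}=\sum_{q=1}^nA_q\,y^{(n-q)}\qquad(n\geq0).
\end{equation}
All such series converge.
\end{prop0}

We will say that such a $y$ is an \emph{eigenvector of exponent $s$}. By \eqref{eq:rec} with $n=0$, the number $s$ is indeed one of the exponents.

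\section{Cyclic systems and tangentially degenerate curves}\label{sec:main}

Our parameter space is the smooth irreducible fourfold
$$\Mc=E^\circ\times E^\circ\times\C\times\C^*.$$
By Proposition \ref{param}, a point $\xi\in\Mc$ gives a function $b\in\Bc$ and a constant $k\neq0$. We associate to $\xi$ the system
\begin{equation}\label{eq:sys}
x_j'=a_jx_j+b_jx_{j+1},\qquad j\in\Z/4,
\end{equation}
where
$$a_j(z)=-k\,i^j\,\wp(i^jz),\qquad b_j(z)=k\,i^j\,b(i^jz).$$
Let $V$ be the four-dimensional space of solutions $x=(x_0,\dots,x_3)$ on $\Hc$. For every $\tau\in\Hc$ the four linear forms $x\mapsto x_j(\tau)$ are a basis of $V^*$. They define four independent points
$$\gamma_0(\tau),\dots,\gamma_3(\tau)\in\Pj(V^*)=\Pj^3 .$$

\subsection{The monodromy}

\begin{prop0}\label{action}
For every $g\in\Gamma$ there are non-zero constants $c_0,\dots,c_3$, unique up to a common factor, such that
$$(T_gx)_j=c_j\cdot(x_{j-r(g)}\circ g)$$
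defines an automorphism $T_g$ of $V$. For all $g,h\in\Gamma$, the operator $T_{gh}$ is proportional to $T_hT_g$. Moreover:
\begin{itemize}
\item[a)] for $g_\infty$ one can take $c_j=1$ for all $j$; we call $S$ the resulting operator;
\item[b)] for $g_2$ one can take $c_0c_2=c_1c_3=-1$; the resulting operator $H$ is diagonalizable, with eigenvalues $i,i,-i,-i$;
\item[c)] the eigenvalues of $T_{g_4}$ are $c,ic,-c,-ic$, for some $c\neq0$.
\end{itemize}
\end{prop0}
\begin{proof}
We have $i\,a_{j-1}(iz)=a_j(z)$ and $i\,b_{j-1}(iz)=b_j(z)$, so the constants $c_j=1$ work for $g_\infty$. A translation by $\omega\in\Lambda$ fixes $a_j$ and multiplies $b_j$ by $\chi(i^j\omega)$. For its lifts we need $c_{j+1}=\chi(i^j\omega)c_j$, and these conditions are compatible because $\sum_ji^j\omega=0$. By composition, $T_g$ exists for all $g$. Since $b\neq0$, a constant diagonal matrix which preserves $V$ is scalar. This gives the uniqueness and the formula for $T_{gh}$.

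In particular $T_{g_2}^2$ is scalar, i.e. $c_0c_2=c_1c_3$, and we can rescale so that $H^2=-1$. Identify $V$ with $\C^4$ by evaluation at the fixed point of $g_2$. Then the matrix of $H$ has zero diagonal, so $\tr H=0$ and b) follows. Similarly, at the fixed point of $g_4$ the operator $T_{g_4}$ becomes the product of a diagonal matrix and a cyclic permutation of order $4$. This proves c).
\end{proof}

The system \eqref{eq:sys} has a double pole at the origin. Nevertheless, the singularity is regular. Write $z^2b(z)=\sum_{n\geq0}\beta_nz^n$, and set $\beta_n=p_n=0$ for $n<0$.

\begin{prop0}\label{local}
The substitution $x_j=\sum_{l=0}^3(i^jz)^ly_l$ transforms \eqref{eq:sys} into a system of type \eqref{eq:fuchs}, whose monodromy on $\Dc$ is the operator $S$ of Proposition \ref{action}. The entries of the matrices $A_q$ are regular functions on $\Mc$. The entries of $A_0$ on the superdiagonal are non-zero, and those above it are zero. Finally,
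\begin{equation}\label{eq:traces}
\tr A_0=-6,\qquad\tr A_0^2=14+4(1+i)k\beta_1 .
\end{equation}
\end{prop0}
\begin{proof}
The system reads $zx_j'=k\sum_n(i^jz)^{n-1}(\beta_nx_{j+1}-p_nx_j)$, that is,
$$\sum_{l}(i^jz)^l(zy_l'+ly_l)=k\sum_{m,n}(i^jz)^{m+n-1}(i^m\beta_n-p_n)\,y_m .$$
The term with $m=n=0$ vanishes, because $\beta_0=p_0=1$. In all the other terms we can write $m+n-1=l+4q$ with $0\leq l\leq3$ and $q\geq0$. We get \eqref{eq:fuchs}, with
$$(A_q)_{lm}=k\,(i^m\beta_n-p_n)-l\,\delta_{q0}\delta_{lm},\qquad n=4q+l+1-m .$$
The identity $x_{j-1}(iz)=\sum_l(i^jz)^ly_l(iz)$ shows that the two definitions of $S$ agree. We have $(A_0)_{lm}=0$ for $m>l+1$, and
$$(A_0)_{l,l+1}=k(i^{l+1}-1),\qquad(A_0)_{ll}=k\beta_1i^l-l,\qquad(A_0)_{l+1,l}=k\beta_2i^l .$$
Then \eqref{eq:traces} follows, since $\sum_{l=0}^3l\,i^l=-2-2i$ and $\sum_{l=0}^2(i^{l+1}-1)i^l=0$.
\end{proof}

By the shape of $A_0$, for any $s\in\C$ there is a unique column $\mathbf r(s)$, with first entry $1$, such that the first three entries of $(A_0-s)\mathbf r(s)$ vanish. Similarly there is a unique row $\mathbf l(s)$, with last entry $1$, such that the last three entries of $\mathbf l(s)(A_0-s)$ vanish. When $s$ is an exponent, they span the right and the left kernel of $A_0-s$. In particular, up to a constant factor, an eigenvector of $S$ of exponent $s$ satisfies
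\begin{equation}\label{eq:lead}
x_j=z^s(1+O(z))\quad\mbox{ on }\Dc,\qquad j=0,\dots,3 .
\end{equation}
We define a regular function on $\Mc\times\C$ by
$$\Theta(\xi,s)=\mathbf l(s+4)\,A_1\,\mathbf r(s).$$

\begin{prop0}\label{nolog}
Assume that $s$ and $s+4$ are exponents of $\xi$, and that the other two exponents are not in $s+4\Z$. Then $S$ has an eigenvector of exponent $s+4$. Moreover, the following are equivalent:
\begin{itemize}
\item[a)] $\Theta(\xi,s)=0$;
\item[b)] $S$ has an eigenvector of exponent $s$;
\item[c)] the eigenspace of $S$ for the double eigenvalue $e^{\pi is/2}$ has dimension $2$.
\end{itemize}
\end{prop0}
\begin{proof}
For $s+4$, the recursion \eqref{eq:rec} has a unique solution with $y^{(0)}=\mathbf r(s+4)$. This gives the first claim and the equivalence of b) and c). For $s$, with $y^{(0)}=\mathbf r(s)$, the only step of the recursion which can fail is $(s+4-A_0)y^{(1)}=A_1\mathbf r(s)$. It is solvable exactly when a) holds.
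\end{proof}

We can now reduce question ({\bf Q}) to a condition on $S$.

\begin{prop0}\label{criterion}
Assume that $S^3$ is scalar. Then $\gamma_0$ induces a morphism $\phi:Y\to\Pj^3$, whose image $C$ is an irreducible curve not contained in a plane. For a general $P\in Y$ the four points $\phi(\sigma^jP)$ are independent, and the tangent line to $C$ at $\phi(P)$ contains $\phi(\sigma P)$.
\end{prop0}
\begin{proof}
By Proposition \ref{action}, $T_g$ is scalar for all $g\in N$. Hence
\begin{equation}\label{eq:shift}
\gamma_0\circ g=\gamma_{r(g)}\qquad\mbox{for all }g\in N .
\end{equation}
Thus $\gamma_0$ induces a holomorphic map $\phi$ on $\Hc/\Gamma_0$, and $\gamma_j$ induces $\phi\circ\sigma^j$.

The operator $S$ is diagonalizable, and the differences of the exponents lie in $\frac43\Z$. In a basis of eigenvectors, the ratios of the coordinates of each $\gamma_j$ on $\Dc$ are therefore meromorphic functions of $z^{1/3}$, which is a local parameter at the corresponding point of $Y$. The other punctures correspond to sets $g(\Dc)$ with $g\in\Gamma$, and $\gamma_0\circ g$ differs from $\gamma_{r(g)}$ by a projective transformation. So $\phi$ extends to a morphism on $Y$. Its image $C$ is irreducible, and it spans $\Pj^3$ since by \eqref{eq:shift} it contains the independent points $\gamma_0(\tau),\dots,\gamma_3(\tau)$.

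For all but finitely many $P\in Y$, the point $\phi(P)$ is a smooth point of $C$ and $P$ is the class of some $\tau\in\Hc$ at which $b$ does not vanish. The equation $x_0'=a_0x_0+b_0x_1$ then shows that $\phi$ is immersive at $P$, and that the tangent line is spanned by $\gamma_0(\tau)=\phi(P)$ and $\gamma_1(\tau)=\phi(\sigma P)$.
\end{proof}

\subsection{Reducible systems}

We identify $\bigwedge^2V$ with the space of skew-symmetric solutions $w=(w_{jl})$ of
\begin{equation}\label{eq:wedge}
w_{jl}'=(a_j+a_l)w_{jl}+b_jw_{j+1,l}+b_lw_{j,l+1},
\end{equation}
by setting $(x\wedge\tilde x)_{jl}=x_j\tilde x_l-x_l\tilde x_j$. It is convenient to introduce the constant
$$\kappa=\frac{1+i}{2k},\qquad\mbox{so that}\qquad(1-i)k=\frac1\kappa,\quad k^2=\frac{i}{2\kappa^2}.$$

\begin{defn0}
A pair $(F,\mu)\in\Bc\times\C$ is \emph{special} for $\xi\in\Mc$ if
\begin{align}
F(z)F(-z)&=\wp^2+2\mu\wp-\mu^2,\label{eq:R1}\\
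(\wp+\mu)\,b(iz)&=-\wp F-\kappa F'.\label{eq:R2}
\end{align}
\end{defn0}

\begin{prop0}\label{bivector}
For $(F,\mu)\in\Bc\times\C$, let $w$ be the skew-symmetric matrix defined by
\begin{equation}\label{eq:w}
w_{01}=\frac{1-i}2\,F,\qquad w_{02}=\wp+\mu,\qquad w_{j+1,l+1}(z)=-i\,w_{jl}(iz).
\end{equation}
Then $w$ is a decomposable element of $\bigwedge^2V$ if and only if $(F,\mu)$ is special for $\xi$.
\end{prop0}
\begin{proof}
The definition is consistent, because $w_{02}$ is even. Writing $f=w_{01}$, we have
$$w_{12}=-if(iz),\quad w_{23}=-f(-z),\quad w_{03}=-if(-iz),\quad w_{13}=i(\wp-\mu).$$
By the rotational symmetry, it is enough to check \eqref{eq:wedge} for the indices $01$ and $13$. The first equation is $f'=-(1-i)k\wp f+ik\,b(iz)(\wp+\mu)$, which is \eqref{eq:R2}. The second one is
$$-2\kappa\wp'=b(iz)F(-z)-b(-iz)F(z).$$
Put $\Pi(z)=F(z)F(-z)$. If \eqref{eq:R2} holds, then after multiplication by $\wp+\mu$ the second equation becomes $\Pi'=2(\wp+\mu)\wp'$. This means that $\Pi=\wp^2+2\mu\wp+c$, for some constant $c$. The Pl\"ucker relation $w_{01}w_{23}-w_{02}w_{13}+w_{03}w_{12}=0$ reads $\Pi(z)+\Pi(iz)=2(\wp^2-\mu^2)$, and it holds exactly when $c=-\mu^2$.
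\end{proof}

Thus a special pair determines a two-dimensional subspace $W\subset V$. Since $Sw=iw$ by \eqref{eq:w}, this subspace is invariant under $S$.

\begin{prop0}\label{exponents}
Let $(F,\mu)$ be special for $\xi$, with $F=z^{-2}(1+\nu z+\cdots)$. Then the components $x_0$ of the elements of $W$ are the solutions of a second order equation with a regular singularity at the origin, whose indicial roots $s_1,s_2$ satisfy
\begin{equation}\label{eq:s12}
s_1+s_2=-3,\qquad s_1s_2=3-i-\frac\nu\kappa-\frac{i\mu}{\kappa^2}.
\end{equation}
If $s_1-s_2\notin\Z$, then $W$ is spanned by eigenvectors of $S$ of exponents $s_1$ and $s_2$, and the other two exponents $s_3,s_4$ of $\xi$ satisfy
\begin{equation}\label{eq:s34}
s_3+s_4=-3,\qquad s_3s_4=3+i-\frac\nu\kappa+\frac{i\mu}{\kappa^2}.
\end{equation}
\end{prop0}
\begin{proof}
Put $h=F'/F=-2/z+\nu+O(z)$. For $x\in W$ we have $w_{12}x_0-w_{02}x_1+w_{01}x_2=0$. Together with \eqref{eq:wedge} for $w_{01}$, this gives
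$$x_0'=a_0x_0+b_0x_1,\qquad x_1'=(h-a_0)x_1-b_1\frac{w_{12}}{w_{01}}\,x_0 .$$
Eliminating $x_1$, we find $x_0''-(b'/b+h)x_0'+Gx_0=0$, where
$$G=k\wp'-k\wp\Big(\frac{b'}b+h\Big)-k^2\wp^2+k^2\,b(z)b(iz)\frac{F(iz)}{F(z)} .$$
An element of $V$ is determined by its component $x_0$, so all the solutions of this equation come from $W$.

Now \eqref{eq:R2}, evaluated at $z$ and at $-iz$, gives
$$b(iz)=-F(z)\,\frac{\wp+\kappa h(z)}{\wp+\mu},\qquad b(z)=-F(-iz)\,\frac{\wp-\kappa h(-iz)}{\wp-\mu}.$$
We have the expansions
\begin{align*}
z^2(\wp+\kappa h(z))&=1-2\kappa z+\kappa\nu z^2+O(z^3),\\
z^2(\wp-\kappa h(-iz))&=1+2i\kappa z-\kappa\nu z^2+O(z^3).
\end{align*}
It follows that $\beta_1=2i\kappa-i\nu$. Using \eqref{eq:R1} at $iz$, it also follows that
\begin{align*}
b(z)b(iz)\frac{F(iz)}{F(z)}&=\frac{\wp^2-2\mu\wp-\mu^2}{\wp^2-\mu^2}\,(\wp+\kappa h(z))(\wp-\kappa h(-iz))\\
&=z^{-4}\big(1+2(i-1)\kappa z-(4i\kappa^2+2\mu)z^2+O(z^3)\big).
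\end{align*}
Moreover $b'/b+h=-4/z+\beta_1+\nu+O(z)$. So the terms in $z^{-4}$ of $G$ cancel, the coefficient of $z^{-3}$ is $-2k+4k+2(i-1)k^2\kappa=0$, and the coefficient of $z^{-2}$ is
$$G_{-2}=-k(\beta_1+\nu)-k^2(4i\kappa^2+2\mu)=3-i-\frac\nu\kappa-\frac{i\mu}{\kappa^2}.$$
The indicial equation is $s(s-1)+4s+G_{-2}=0$, which proves \eqref{eq:s12}.

Assume $s_1-s_2\notin\Z$. The two elements of $W$ with $x_0=z^{s_a}(1+O(z))$, $a=1,2$, given by the Frobenius method are eigenvectors of $S^4$ with distinct eigenvalues. As $W$ is invariant under $S$, they are eigenvectors of $S$, and by \eqref{eq:lead} their exponents are $s_1,s_2$. From \eqref{eq:traces} we get $s_3+s_4=-3$ and
$$18-2(s_1s_2+s_3s_4)=\tr A_0^2=14+\frac{4i\beta_1}\kappa=6+\frac{4\nu}\kappa .$$
This gives \eqref{eq:s34}.
\end{proof}

Next we show that these exponents can be prescribed, and that they determine the system up to finitely many choices.

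\begin{prop0}\label{finite}
Let $s_1,\dots,s_4$ be real numbers with $s_1+s_2=s_3+s_4=-3$. The set of points $\xi\in\Mc$ which have a special pair satisfying \eqref{eq:s12} and \eqref{eq:s34} is finite and non-empty.
\end{prop0}
\begin{proof}
Conditions \eqref{eq:s12} and \eqref{eq:s34} are equivalent to
\begin{equation}\label{eq:ad}
\mu=\alpha\kappa^2,\qquad\nu=(\alpha+\delta)\kappa,
\end{equation}
where the constants $\alpha,\delta$ are defined by
$$s_3s_4-s_1s_2=2i(1+\alpha),\qquad s_1s_2+s_3s_4=6-2(\alpha+\delta).$$
The real part of $\alpha$ is $-1$. Hence $\alpha\neq0$, and we only need to consider $\mu\neq0$.

Put $e_\pm=(-1\pm\sqrt2)\mu$. By Proposition \ref{param}, the functions $F\in\Bc$ which satisfy \eqref{eq:R1} are given by a constant $\nu$ and two points $(e_+,\eta_+)$, $(e_-,\eta_-)$ of $E^\circ$, so that
\begin{equation}\label{eq:eta}
\eta_\pm^2=4e_\pm^3-4e_\pm .
\end{equation}
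For such a function, formula \eqref{eq:logder} reads
$$\frac{F'}F=\nu+\frac{\eta_+}{2(\wp-e_+)}+\frac{\eta_-}{2(\wp-e_-)}+\frac{(\wp+\mu)\wp'}{(\wp-e_+)(\wp-e_-)} .$$
Given $F$, $\mu$ and $\kappa\neq0$, equation \eqref{eq:R2} defines a meromorphic function $b$, which has the leading term and the behaviour under translations required in $\Bc$. So $b\in\Bc$ if and only if $b(iz)$ has no poles at the zeros of $\wp+\mu$. At these points $F$ does not vanish, by \eqref{eq:R1}. The last term of $F'/F$ is divisible there by $\wp+\mu$, and the other terms are rational functions of $\wp$, regular at $\wp=-\mu$. Hence $\wp+\kappa F'/F$ is divisible by $\wp+\mu$, i.e. $b\in\Bc$, if and only if
$$\nu=\frac\mu\kappa+\frac{\eta_+-\eta_-}{2\sqrt2\,\mu}.$$
In view of \eqref{eq:ad}, this says that
\begin{equation}\label{eq:diff}
\eta_+-\eta_-=d,\qquad\mbox{where }d=2\sqrt2\,\delta\mu\kappa .
\end{equation}

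The square roots $\eta_\pm$ in \eqref{eq:eta} can be chosen to satisfy \eqref{eq:diff} exactly when the product of the four numbers $d\pm\eta_+\pm\eta_-$ is zero, i.e. when
$$(\eta_+^2-\eta_-^2)^2-2d^2(\eta_+^2+\eta_-^2)+d^4=0 .$$
Here $\eta_+^2-\eta_-^2=8\sqrt2\,(5\mu^3-\mu)$ and $\eta_+^2+\eta_-^2=-8(7\mu^3-\mu)$, while $d^2=4\rho\mu^3$ with $\rho=2\delta^2/\alpha$. Setting $X=\mu^{-2}$ and dividing by $16\mu^6$, we obtain
\begin{equation}\label{eq:quad}
8(5-X)^2+4\rho(7-X)+\rho^2=0 .
\end{equation}
This quadratic equation has a non-zero root: its linear coefficient vanishes only for $\rho=-20$, and in that case its constant term is $40$.

Each non-zero root of \eqref{eq:quad} gives a finite, non-empty set of values of $\mu,\kappa,\nu,\eta_+,\eta_-$ which satisfy \eqref{eq:ad}, \eqref{eq:eta} and \eqref{eq:diff}. These values determine $F$, $b$ and $k$, and all the required points $\xi$ arise in this way.
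\end{proof}

\subsection{Deformation of the reducible systems}

Fix an integer $n\geq1$. From now on we set
\begin{equation}\label{eq:choice}
s_1=-\frac{13}6-2n,\qquad s_2=-\frac56+2n,\qquad s_3=s_1+4,\qquad s_4=s_2-4 .
\end{equation}
Then $s_1+s_2=s_3+s_4=-3$ and $s_2-s_1=\frac43+4n$. If these are the exponents of $\xi$, then $S$ has the two double eigenvalues $\lambda_1=e^{\pi is_1/2}$ and $\lambda_2=e^{\pi is_2/2}$. Their product is $i$, and their ratio is a primitive cube root of unity.

\begin{prop0}\label{rigid}
Assume that $\xi\in\Mc$ has the exponents \eqref{eq:choice}, and that $\Theta(\xi,s_1)=0$, $\Theta(\xi,s_4)\neq0$. Then $\xi$ belongs to the finite set of Proposition \ref{finite}.
\end{prop0}
\begin{proof}
By Proposition \ref{nolog}, the eigenspace $V_1$ of $S$ for $\lambda_1$ has dimension $2$, while the eigenspace for $\lambda_2$ is spanned by an eigenvector $\tilde x$ of exponent $s_2$.

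We first look for an invariant bivector, arguing as in \cite{Scott}. The operators $S_0=e^{-\pi i/4}S$ and $H$ have determinant $1$, so they act on $\bigwedge^2V$ preserving the non-degenerate form given by the wedge product. The fixed space of $S_0$ in $\bigwedge^2V$ is $V_1\wedge\tilde x$. Hence the image of $S_0-1$ has dimension $4$. By Proposition \ref{action} b), the image of $H-1$ in $\bigwedge^2V$ has dimension $2$.

The operator $(HS_0)^{-1}$ is proportional to $T_{g_4}$ and has determinant $1$. By Proposition \ref{action} c), its eigenvalues on $V$ are the four primitive eighth roots of unity. So $HS_0$ fixes a non-zero $w'\in\bigwedge^2V$, and
$$(S_0-1)w'=-(H-1)S_0w' .$$
If this vector is zero, then $w'$ is fixed by $S_0$ and $H$. Otherwise the images of $S_0-1$ and $H-1$ span a subspace of dimension at most $5$, and any vector orthogonal to it is fixed by $S_0$ and $H$. In both cases we find a non-zero bivector
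$$w=x\wedge\tilde x,\quad x\in V_1,\qquad\mbox{with}\qquad Sw=iw,\quad Hw=w .$$

We claim that a multiple of $w$ has the form \eqref{eq:w}. Since $g_2$ and $g_\infty$ generate $\Gamma$, the bivector $w$ is an eigenvector of every $T_g$. It is fixed by $S^4$, hence by all the operators $T_g^{-1}S^4T_g$, which are the pull-backs by the conjugates of $g_\infty^4$. Thus the entries $w_{jl}$ are single-valued on $\C\setminus\Lambda$. Taking for $g$ a lift of a translation, we see that each entry is multiplied by a constant under $z\mapsto z+\omega$, $\omega\in\Lambda$.

The relation $Sw=iw$ is the last condition of \eqref{eq:w}. It implies that $w_{02}$ is even and that $w_{13}(z)=-iw_{02}(iz)$. By Proposition \ref{action} b), the relation $Hw=w$ gives $w_{02}(\varpi-z)=w_{02}(z)$ and $w_{13}(\varpi-z)=w_{13}(z)$. Therefore $w_{02}$ has the periods $\varpi$ and $i\varpi$.

The eigenvector $x$ has exponent $s_1$ or $s_3$. By \eqref{eq:lead}, at the origin all the entries $w_{jl}$ are $O(z^{-2})$ in the first case, and $O(z^2)$ in the second case. In the second case $w_{02}=0$, and then $w_{01}'=-\kappa^{-1}\wp\,w_{01}$ forces the meromorphic function $w_{01}$ to vanish. This gives $w=0$, a contradiction. So $x$ has exponent $s_1$, and $w_{02}$ is an even elliptic function with at most a double pole.

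The Wronskian of $x_0$ and $\tilde x_0$ equals $b_0w_{01}$, and it has order exactly $s_1+s_2-1=-4$ at the origin. Thus $w_{01}$ has a double pole, and after rescaling $w$ we have $w_{01}=\frac{1-i}2F$ with $F\in\Bc$. Comparing the terms in $z^{-4}$ of \eqref{eq:wedge} for $w_{01}$, we get $w_{02}=\wp+\mu$ for some $\mu\in\C$. This proves the claim.

By Proposition \ref{bivector} the pair $(F,\mu)$ is special for $\xi$, with $W=\langle x,\tilde x\rangle$. The indicial roots in Proposition \ref{exponents} are then $s_1$ and $s_2$, so \eqref{eq:s12} and \eqref{eq:s34} hold.
\end{proof}

\begin{prop0}\label{exist}
For every $n\geq1$ there is a point $\xi\in\Mc$ such that $S^3$ is scalar. One can choose $\xi$ so that $S$ has eigenvectors of exponents $s$, $s+4$ and $t$, for some real numbers $s,t$ with $t-s>4n$.
\end{prop0}
\begin{proof}
Let $\xi_0$ be a point of the set of Proposition \ref{finite}, for the numbers \eqref{eq:choice}. By Proposition \ref{exponents}, its exponents are $s_1,\dots,s_4$ and $S$ has an eigenvector of exponent $s_1$. Hence $\Theta(\xi_0,s_1)=0$, by Proposition \ref{nolog}.

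If also $\Theta(\xi_0,s_4)=0$, then $S$ is diagonalizable with eigenvalues $\lambda_1,\lambda_1,\lambda_2,\lambda_2$. In this case we take $\xi=\xi_0$ and $(s,t)=(s_1,s_2)$.

Assume then $\Theta(\xi_0,s_4)\neq0$. Let $Z\subset\Mc\times\C^2$ be the set of triples $(\xi,s,t)$ such that $\Theta(\xi,s)=0$ and the exponents of $\xi$, with multiplicity, are
$$s,\qquad s+4,\qquad t,\qquad t'=-10-2s-t .$$
These four numbers have sum $-6$, and $\tr A_0=-6$ on the whole of $\Mc$. So the condition on the exponents involves only three coefficients of the characteristic polynomial of $A_0$. Hence $Z$ is defined by four regular functions on an irreducible variety of dimension $6$, and all its components have dimension at least $2$.

Let $Z_0$ be a component through $(\xi_0,s_1,s_2)$, and consider the projection $Z_0\to\C^2$. By Proposition \ref{rigid}, the open subset $\Theta(\xi,s_4)\neq0$ of the fiber over $(s_1,s_2)$ is finite, and it contains our point. By the theorem on the dimension of fibers, the projection is dominant. Its image thus contains a non-empty Zariski open subset of $\C^2$.

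On the other hand, the set of pairs
$$(s,t)=\Big(\frac12+m,\ \frac12+m+\frac43+4m'\Big),\qquad m,m'\in\Z,\quad m'\geq n,$$
is Zariski dense in $\C^2$. So there is a point $(\xi,s,t)\in Z_0$ with $(s,t)$ of this form. For this point
$$t-s=\frac43+4m',\qquad t'-s=-\frac43-4(m+m'+3).$$
Proposition \ref{nolog} applies, and shows that the eigenspace of $S$ for $\lambda=e^{\pi is/2}$ has dimension $2$ and contains eigenvectors of exponents $s$ and $s+4$. The other two eigenvalues are $e^{\pm2\pi i/3}\lambda$, and their eigenvectors have exponents $t$ and $t'$. Hence $S$ is diagonalizable and $S^3=\lambda^3$.
\end{proof}

Combining Proposition \ref{criterion} with Proposition \ref{exist}, we obtain the answer to Terracini's question.

\begin{thm0}\label{main}
There exist tangentially degenerate curves $C\subset\Pj^3$ over $\C$, of arbitrarily large degree.

More precisely, for every $n\geq1$ there is a morphism $\phi:Y\to\Pj^3$ whose image $C$ is an irreducible non-planar curve of degree greater than $n$, with the following property. For a general $P\in Y$ the points
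$$\phi(P),\quad\phi(\sigma P),\quad\phi(\sigma^2P),\quad\phi(\sigma^3P)$$
are independent, and the tangent line to $C$ at each of them contains the next one, in cyclic order.
\end{thm0}
\begin{proof}
Take $\xi$ as in Proposition \ref{exist} and $\phi$ as in Proposition \ref{criterion}. Only the bound on the degree remains to be proved. Let $P_0\in Y$ be the puncture corresponding to $\Dc$, with local parameter $z^{1/3}$. By \eqref{eq:lead}, the eigenvectors of exponents $s$, $s+4$, $t$ define three planes whose pull-backs vanish at $P_0$ to orders $a$, $a+12$, $a+3(t-s)$, for some $a\geq0$. The ramification index at $P_0$ of the map from $Y$ to the normalization of $C$ divides these orders, so it divides $12$. Hence the third plane meets $C$ with multiplicity at least $(t-s)/4>n$.
\end{proof}

\begin{coro0}
There are irreducible non-planar curves in $\Pj^3$ over $\C$ whose general osculating plane is tangent to the curve at a second point.
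\end{coro0}
\begin{proof}
Take the curves of Theorem \ref{main}. By \eqref{eq:sys}, for general $\tau$ the osculating plane at $\gamma_0(\tau)$ is spanned by $\gamma_0(\tau),\gamma_1(\tau),\gamma_2(\tau)$. The last two points span the tangent line at $\gamma_1(\tau)$.
\end{proof}

\begin{rem0}
The differences of the exponents lie in $\frac43\Z$. Hence, at the eight ramification points of $u:Y\to\Pj^1$, the vanishing orders of the pull-backs of planes are all divisible by $4$. A common factor in the orders of a branch is exactly what the hypothesis of \cite{Kaji14} rules out. Theorem \ref{main} shows that the restrictions on the singularities in \cite{Kaji86, BolPir, Kaji14} cannot simply be dropped.
\end{rem0}

\begin{rem0}
For given $(s,t)$, the points $\xi$ of Proposition \ref{exist} are the solutions of four explicit polynomial equations on $\Mc$. The proof shows that solutions exist for suitable pairs $(s,t)$, but it does not single out such a pair. So we do not know the least degree of a tangentially degenerate curve. The construction is also specific to $\Pj^3$, and we do not know whether a complex curve spanning $\Pj^m$, $m\geq4$, can meet its general tangent line again.
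\end{rem0}

\end{document}
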